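\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bD}{\mathsf{D}}
\newcommand{\bE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\RG}{R\Gamma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
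\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}
\title{Separation of variables and derived categories of elliptic
Garnier spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decompose the derived category of the $2g$-dimensional elliptic
Garnier space into categories of elliptic difference modules in
$g,g-2,g-4,\dots$ variables. This holds for every $g$ and every
non-torsion step. For resonant parameters, the reducible equations
add blocks of Eisenstein type.
\end{abstract}

\section{Introduction}

\subsection{}

Okounkov and Rains \cite{OR} realized the phase space of the elliptic
Painlev\'e equation as a symplectic leaf in a moduli space of
1-dimensional sheaves on a Sklyanin plane. The other leaves carry
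higher dimensional analogs of that equation. Rains \cite{Rains1} then
showed that the points of these leaves are linear difference equations
on an elliptic curve.

For the 2-dimensional leaves he proved more: the universal sheaf gives
a derived equivalence between the moduli space and the noncommutative
surface itself. In other words, every difference module is a
superposition of the equations parametrized by the leaf. Rains suggests
in \cite{Rains2} that this is the first case of a geometric Langlands
correspondence for difference equations. Such a correspondence is also
expected on gauge-theoretic grounds \cite{EP}. The proof in \cite{Rains1}
depends on both sides being surfaces.

In this paper we describe the derived category for a series of leaves
that has a member $X$ in every dimension $2g$. These are the moduli
spaces of second order equations, the phase spaces of the elliptic
Garnier system \cite{OrmerodRains,Yamada}. On the Sklyanin plane they
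correspond to sheaves of degree $g+2$ which meet the cubic in one point
of multiplicity $g$ and in $2g+6$ simple points. The case $g=1$ is the
elliptic Painlev\'e space.

\subsection{}

The commutative limit tells us what to expect. There $X$ is a family of
Jacobians of hyperelliptic curves $C$ of genus $g$, which move on a
rational surface, and it is its own Fourier--Mukai partner. A line bundle
of degree $g$ on $C$ is uniquely a product of a power of the
hyperelliptic bundle and of $\cO(D)$, where $D$ is effective and contains
no fiber of $C\to\bP^1$, see \cite{Mumford}. The points of $D$ are the
\emph{separated variables} of the integrable system. Their number
$$
k=g,\ g-2,\ g-4,\ \dots
$$
stratifies $X$, and the complement of the open stratum has codimension two.

The step $\tau$ of the difference equation deforms $X$ as a variety, and
it should deform the partner into a noncommutative space. On the $k$th
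stratum, the separated variables should then become the arguments of
symmetric difference operators in $k$ variables. This picture is only a
motivation and will not be used in the proofs.

\subsection{}

In Section \ref{s_mod} we define an explicit category $\cA_k$ of
symmetric elliptic difference modules in $k$ variables. Our main result,
Theorem \ref{t1}, is a semiorthogonal decomposition
\begin{equation}
\big\langle \cA_g,\ \cA_{g-2},\ \cA_{g-4},\ \dots \big\rangle
\label{main}
\end{equation}
of the derived category of the moduli space. The functors are given by
external tensor powers of the universal equation. In particular, every
symmetric difference module in at most $g$ variables has a spectral
decomposition over $X$, and these modules account for all sheaves on $X$.

The theorem holds for every $\tau$ of infinite order, and reducible
equations are allowed. When they exist, \eqref{main} describes the stable
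locus, and Theorem \ref{t2} describes the rest of the moduli stack.

A concrete consequence is the following Plancherel formula. Let $\xi_x$ be
the fiber of the universal equation at $x$, a bundle of rank $2$ on $X$.
Let $x_1,\dots,x_k$ and $y_1,\dots,y_k$, where $0\le k\le g$, be two
collections of points, each lying in $k$ distinct ordinary orbits in the
sense of Section \ref{s_orbits}. Then
\begin{equation}
\Ext^\bullet_X\Big(\bigotimes \xi_{x_i},\bigotimes\xi_{y_i}\Big)=
\begin{cases}
\Lambda^\bullet\C^k & \textup{if the two sets of orbits agree,}\\
0 & \textup{otherwise.}
\end{cases}
\label{planch}
\end{equation}
For $k=0$ this says that $\RG(X,\cO)=\C$.

\subsection{}

For differential equations, the case $g=1$ is a theorem of Arinkin
\cite{Arinkin1}, see also \cite{AF}. It rests on an orthogonality
statement for the bundles $\xi_x$, and a vanishing theorem of this kind for
$g=2$ is due to Matsubara \cite{Matsubara}. External tensor powers enter
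the Langlands correspondence through Drinfeld's work \cite{Drinfeld}.
Their relation to separation of variables \cite{Sklyanin} is explained in
\cite{Frenkel}.

The shape of \eqref{main} is close to the decomposition found by Tevelev
and Torres \cite{TT} for moduli of rank two bundles on a curve, and the
bundles \eqref{nabla} below are analogs of their tensor bundles. Krug
\cite{Krug} uses large external powers to get embeddings in the opposite
direction, from a projective moduli space to a symmetric power.

Since $X$ is not proper, one cannot simply deform from $\tau=0$. We
combine three ideas instead. Teleman's weight estimates
\cite{Teleman1,Teleman2} move the cohomology of $X$ to a stack of bundles,
where it vanishes for a parity reason unless the points pair up along
orbits. As in \cite{Arinkin2}, a comparison of cohomological dimension
with the codimension of the support reduces everything to generic
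pairings. Those are handled by a computation with opers, in the spirit of
\cite{BD}.

\subsection{}

We do not treat equations of higher order, or singular points that
collide modulo the shifts. Also, we describe the noncommutative side by
its strata. The functors that glue the strata come from $X$, and we do not
construct the glued category independently.

We write $\bD(Y)$ for the dg category of quasicoherent complexes on $Y$.
Functors and fibers are derived. The support of a complex is the set of
points, closed or not, where its fiber is nonzero. We use that, for
Noetherian $Y$, a complex with empty support vanishes and the residue
fields generate $\bD(Y)$, see \cite{Neeman}. To reach the nonclosed
points we will extend scalars, and $\F$ always denotes an algebraically
closed extension of $\C$. A list of subcategories is a semiorthogonal
decomposition if there are no morphisms from right to left and the
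subcategories generate everything under cones and direct sums.

\section{Second order equations}

\subsection{}\label{s_orbits}

Let $E$ be a complex elliptic curve with two maps $\pi_i:E\to\bP_i$,
$i=0,1$, of degree $2$ to projective lines. Let $s_0,s_1$ be the
corresponding involutions. We assume that the translation
$$
\tau=s_0s_1
$$
has infinite order. Equivalently, $\pi_0^*\cO(1)\otimes\pi_1^*\cO(-1)$
is not torsion. By an \emph{orbit} we mean an orbit of the infinite
dihedral group $\Gamma=\langle s_0,s_1\rangle$.

It is useful to draw a graph. Its vertices are the points of
$$
\sP=\bP_0\sqcup\bP_1\,,
$$
and each $w\in E$ is an edge that joins $\pi_0(w)$ to $\pi_1(w)$. The
components of this graph are the orbits. A free orbit is a line, infinite
in both directions. Any other orbit is a ray that starts at a branch point
of $\pi_0$ or $\pi_1$, and we call it \emph{ramified}.

Fix $g\ge1$, a line bundle $\cL$ of degree $g+3$ on $E$, and a nonzero
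section
$$
\delta\in H^0\big(E,\cL^2\otimes\pi_0^*\cO(1)\otimes\pi_1^*\cO(-1)\big)
$$
with divisor $\Sigma=p_1+\dots+p_{2g+6}$. We assume that the points $p_a$
lie in distinct free orbits. We call these orbits \emph{singular}, and the
other free orbits \emph{ordinary}. No further assumptions will be made.

\subsection{}

An \emph{equation} is a triple $M=(V_0,V_1,B)$, where $V_i$ is a vector
bundle on $\bP_i$ and
$$
B:\pi_0^*V_0\to\pi_1^*V_1\otimes\cL
$$
is invertible away from $\Sigma$. In rational frames, a solution is a pair
of vector functions with $v_i(s_iw)=v_i(w)$ and $v_1=Bv_0$. Eliminating
$v_1$ gives the symmetric difference equation
$$
v_0(\tau w)=B(s_1w)^{-1}B(w)\,v_0(w)\,.
$$
See \cite{Rains1,Rains2} for the dictionary between such triples and
sheaves on noncommutative surfaces. We will not need it.

Let $\fX$ be the stack of equations of rank $2$ equipped with isomorphisms
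$\det V_i\cong\cO(-1)$, such that
$$
\det B=\delta\,.
$$
Other degrees reduce to these by twists and Hecke modifications. We set
$B^\dagger=\delta B^{-1}$. The two universal bundles form a bundle $V$ on
$\fX\times\sP$, and $\xi_x$ is its restriction to $\fX\times\{x\}$. Note that
$\xi_x^\vee\cong\xi_x$, and that $B$ identifies the bundles $\xi_x$ along any
orbit that is not singular.

\subsection{}

\begin{Lemma}\label{l_rigid}
A rational homomorphism between two equations is regular.
\end{Lemma}

\begin{proof}
Its poles form a finite set of vertices. If an edge is not one of the
$p_a$, then there is a pole at one of its ends exactly when there is a pole
at the other. After the edges $p_a$ are removed, all components of the graph
are still infinite.
\end{proof}

Suppose $M\in\fX$ is reducible, that is, $B$ preserves a pair of line
subbundles $N=(N_0,N_1)$, of degrees $a$ and $b$. Then $B$ vanishes on $N$
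along a part $\Sigma_I$ of $\Sigma$, and on $N'=M/N$ along the complementary
part. Therefore
\begin{equation}
\cL\otimes\pi_0^*\cO(-a)\otimes\pi_1^*\cO(b)\cong\cO(\Sigma_I)\,.
\label{res}
\end{equation}
Since $\tau$ has infinite order, $I$ determines $a$ and $b$, and hence $N$
and $N'$. By Lemma \ref{l_rigid}, there are no nonzero rational
homomorphisms between $N$ and $N'$. Exactly one of the bundles $N_0,N'_0$
has nonnegative degree.

A solution $r=(I,a,b)$ of \eqref{res} with $a\ge0$ will be called a
\emph{resonance}. There are finitely many, and there are none for very
general $\cL$ and $\delta$. We call $M$ \emph{stable} if it has no
subequation of rank one with $\deg N_0\ge0$. The stable locus $X\subset\fX$
is open, by Lemma \ref{l_strata} below.

\subsection{}\label{s_kos}

Let $\fB$ be the stack of pairs $(V_0,V_1)$ with the above determinants.
It is smooth of dimension $-6$, and is stratified by the splitting types
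\begin{equation}
V_0\cong\cO(a)\oplus\cO(a-\alpha)\,,\qquad
V_1\cong\cO(b)\oplus\cO(b-\beta)\,,
\label{split}
\end{equation}
where $\alpha,\beta$ are odd and positive. Let $\fB_n$ be the open part on which
$\alpha,\beta\le n$. The entry of $B$ that goes from $\cO(a)$ to $\cO(b-\beta)$
is a section of a line bundle of degree
\begin{equation}
g+3-\alpha-\beta\,.
\label{corner}
\end{equation}
Thus $\alpha+\beta\le g+3$ if $M$ is irreducible. The reducible $M$ also
form a bounded family, so $\fX$ lies over some $\fB_n$ and has finite type.

The complex
$$
R=\RG\big(E,\pi_0^*V_0^\vee\otimes\pi_1^*V_1\otimes\cL\big)
$$
has rank $4g+12$. Allowing poles along a large divisor, we represent it on
$\fB_n$ by a map of vector bundles $R^0\to R^1$. Then $\fX$ is cut out in the
total space of $R^0$ by a section of $R^1$ and by $2g+6$ functions. The
latter are the coordinates of the image of $\det B-\delta$ under a linear
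projection to $H^0(\cO(\Sigma))$.

\begin{Lemma}\label{l_smooth}
These equations form a regular sequence. The stack $X$ is smooth of
dimension $2g$, and its automorphism groups are $\{\pm1\}$.
\end{Lemma}

\begin{proof}
The expected dimension is $(4g+12)-6-(2g+6)=2g$. Let $\cK$ be the sheaf of
maps $\dot B$ with $\operatorname{tr}(B^\dagger\dot B)=0$. Since $B^\dagger$
vanishes nowhere, the cokernel of the differential of our equations is the
cokernel of
$$
H^1(\bP_0,\ad V_0)\oplus H^1(\bP_1,\ad V_1)\to H^1(E,\cK)\,.
$$
By Serre duality, a functional on it has the form $\psi\,dw$, where $\psi$ is
a traceless rational endomorphism of $\pi_0^*V_0$ and the traces of
$\psi\,dw$ along $\pi_0$ and $\pi_1$ vanish. As $s_i^*dw=-dw$, this means that
$\psi$ is an endomorphism of $M$. By Lemma \ref{l_rigid}, all endomorphisms
of $M$ are scalars unless $M=N\oplus N'$. There are finitely many such sums and
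they are unstable. Away from them $\fX$ is smooth of dimension $2g$, and the
lemma follows.
\end{proof}

\subsection{}

For a resonance $r$, let $\fS_r$ be the derived stack of triangular data of
type $r$. It is defined like $\fX$, with $V_i$ replaced by flags
$N_i\subset V_i$ and with $B$ required to preserve them.

\begin{Lemma}\label{l_strata}
We have
$$
\fS_r\cong\big[(\mathbb{A}^{g+1}\times\Spec\C[\varepsilon])/\Gm\big]\,,
\qquad \deg\varepsilon=-1\,,
$$
where $\Gm$ acts with weights $1,-1,2,0$ on $N$, $N'$, $\mathbb{A}^{g+1}$ and
$\varepsilon$, respectively. The map $i_r:\fS_r\to\fX$ is a quasi-smooth closed
immersion. Its normal bundle has rank $g+1$ and weight $-2$. The images of
the maps $i_r$ are disjoint and cover $\fX\setminus X$.
\end{Lemma}

\begin{proof}
The relative tangent complex of $i_r$ is the total complex of
$$
\bigoplus_i\RG(\bP_i,N_i^\vee\otimes N'_i)\to
\RG(E,\pi_0^*N_0^\vee\otimes\pi_1^*N'_1\otimes\cL)\,.
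$$
Its $H^0$ is $\Hom(N,N')=0$. As in the previous proof, a functional on its
$H^2$ is a rational homomorphism $N'\to N$, hence zero. Its Euler
characteristic is $-2a-2b-(g+1-2a-2b)=-(g+1)$. So $i_r$ is quasi-smooth and
unramified, with the stated normal bundle. An equation contains at most one
destabilizing subequation. By Lemma \ref{l_rigid}, every nonzero map $N\to M$
has saturated image, so $i_r$ satisfies the valuative criterion of
properness. Hence it is a closed immersion.

The diagonal entries of $B$ satisfy the equation $B'B''=\delta$, whose
tangent complex is $\RG(E,\cO)$. Modulo the two diagonal tori, they form the
stack $B\Gm\times\Spec\C[\varepsilon]$. The stack $\fS_r$ is the bundle of
extensions of $N'$ by $N$ over it. By the first computation with $N$ and $N'$
exchanged, this is a vector bundle of rank $g+1$.
\end{proof}

\section{Difference modules and the main theorem}\label{s_mod}

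\subsection{}

Let $\rho:\bE\to E$ be the square root stack of $\Sigma$. It is the orbifold
with local charts $t=u^2$ at the points $p_a$. A sheaf $\cV$ on $\bE$ gives
two sheaves on $E$,
$$
\cV_0=\rho_*\cV\,,\qquad
\cV_1=\rho_*\cV(\tfrac12\Sigma)\otimes\cL^{-1}\,,
$$
and a map $\cV_0\to\cV_1\otimes\cL$. A \emph{difference module} is a pair of
complexes $V\in\bD(\sP)$, $\cV\in\bD(\bE)$ with isomorphisms
$\pi_i^*V\cong\cV_i$. Thus difference modules form the limit of the diagram
\begin{equation}
\bD(\sP)\longrightarrow\bD(E\sqcup E)\longleftarrow\bD(\bE)\,.
\label{span}
\end{equation}

Every family of equations in $\fX$ is a family of difference modules. Indeed,
near $p_a$ we can write $B=\operatorname{diag}(1,t)$, and take for $\cV$ the
bundle spanned by $e_1$ and $ue_2$, where $e_1,e_2$ is the frame of
$\pi_1^*V_1\otimes\cL$. Both characters of $\mu_2$ occur in the fiber of $\cV$ at
$p_a$, and $\det\cV$ is pulled back from a fixed line bundle on $\bE$.

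\subsection{}

A difference module in $k$ variables is an object of the limit of the $k$th
power of \eqref{span}. It consists of complexes on all products
$Y_1\times\dots\times Y_k$, where $Y_i\in\{\sP,E\sqcup E,\bE\}$, matched as
above in each variable. Let $\cS_k$ be the category of $S(k)$-equivariant
difference modules in $k$ variables. The functors in \eqref{span} preserve
limits and colimits, so in $\cS_k$ both are computed termwise. An object
vanishes as soon as its term on $\sP^k$, or on $\bE^k$, vanishes.

We define
$$
\cA_k\subset\cS_k
$$
as the full subcategory of objects for which the transposition $(12)$ acts
trivially on the pullback along the diagonal $\bE^{k-1}\to\bE^k$. For $k\le1$
there is no condition, and $\cA_0=\bD(\mathrm{pt})$. The subcategory $\cA_k$ is
closed under limits and colimits.

Away from the singular orbits, an object of $\cA_k$ is a complex on $E^k$ with
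an $\cL$-twisted action of the affine Weyl group $\Gamma^k\rtimes S(k)$, such that
stabilizers act trivially on fibers. The same descent condition describes
modules over the quantum Toda lattice \cite{Lonergan}.

\subsection{}

The external powers of the universal equation define functors
$$
\Phi_k:\bD(X)\to\cS_k\,,\qquad
\Phi_k(\cG)=\RG\big(X,\cG\otimes M^{\boxtimes k}\big)\,.
$$
They preserve limits and colimits, so they have left adjoints $\Psi_k$. The part
of $\Phi_k(\cG)|_{\bE^{k-1}}$ on which $(12)$ acts by $-1$ is
\begin{equation}
\det\cV\boxtimes\Phi_{k-2}(\cG)\,.
\label{wedge}
\end{equation}
Hence $\Ker\Phi_k\subset\Ker\Phi_{k-2}$, and
\begin{equation}
\Phi_k(\cG)\in\cA_k\iff\Phi_{k-2}(\cG)=0\,.
\label{crit}
\end{equation}
Here $\Phi_k=0$ for $k<0$.

The automorphism $-1$ splits $\bD(\fX)$ and $\bD(X)$ into even and odd
parts. The two parts are equivalent, because $\Ker B(p_1)$ is an odd line bundle.
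For $X$, each is the derived category of the coarse moduli space. We mark by
the superscript $(g)$ the part on which $-1$ acts by $(-1)^g$.

\begin{Theorem}\label{t1}
For $0\le k\le g$, the functor $\Psi_k:\cA_k\to\bD(X)$ is fully faithful. These
functors give a semiorthogonal decomposition
$$
\bD(X)^{(g)}=\big\langle\cA_g,\ \cA_{g-2},\ \cA_{g-4},\ \dots\big\rangle\,,
$$
which ends with $\cA_1$ or $\cA_0$.
\end{Theorem}

For a resonance $r$ and $w\in\Z$, let $\Eis_{r,w}\subset\bD(\fX)$ be generated
by $i_{r*}\cO(w)$, where $\cO(w)$ is the character of $\Gm$ of weight $w$. We
embed $\bD(X)$ in $\bD(\fX)$ by the direct image.

\begin{Theorem}\label{t2}
Each $\Eis_{r,w}$ is equivalent to the category of dg modules over
$\C[\varepsilon]$, and
$$
\bD(\fX)^{(g)}=\big\langle\cA_g,\ \cA_{g-2},\ \dots,\
\{\Eis_{r,w}\}\big\rangle\,.
$$
Here $r$ runs over the resonances, and $w\equiv g \bmod 2$ is taken in
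increasing order.
\end{Theorem}

The proofs occupy the rest of the paper.

\subsection{}\label{s_local}

We first describe the points of $\cA_k$. Work over $\F$, and choose a formal
disc in each orbit as follows. In an ordinary orbit, take the neighborhood in $E$
of any edge. In a ramified orbit, take the neighborhood in $\sP$ of the initial
vertex. In a singular orbit, take the $u$-disc at $p_a$, with its action of $\mu_2$.

Let $z$ be an unordered collection of $k$ orbits, repetitions allowed. The
product of the corresponding discs is
$$
\fh_z=\Spec\F[[u_1,\dots,u_k]]\,.
$$
Let $G_z$ be the group generated by permutations of the variables that belong
to the same orbit, and by sign changes of the variables that belong to singular
orbits. Let $W_z\subset G_z$ be the normal subgroup generated by the
transpositions. Both are reflection groups. The factors of $G_z$ have types $A$ and
$B$, and those of $W_z$ have types $A$ and $D$. In particular,
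$$
T_z=\fh_z/W_z
$$
is regular, $\fh_z$ is flat over it, and $G_z/W_z$ is a power of $\mu_2$. For a
character $\chi$ of $G_z/W_z$, let
$$
\Delta_z^\chi=\big(\cO_{\fh_z}\otimes_{\cO_{T_z}}\F\big)\otimes\chi\,.
$$
This module has length $|W_z|$.

\begin{Lemma}\label{l_local}
Objects of $\cS_k\otimes\F$ supported on $z$ are the same as $G_z$-equivariant
complexes on $\fh_z$ supported at the origin. Such an object lies in
$\cA_k\otimes\F$ if and only if it is pulled back from $T_z$. The objects
$\Delta^\chi_z$, for all $\F$, $z$ and $\chi$, generate $\cA_k$.
\end{Lemma}

\begin{proof}
On complexes supported on one orbit, \eqref{span} breaks up into a diagram
indexed by a component of our graph, which is a tree. The term at the chosen
disc determines all the others, with no constraint. This gives the first claim
for $k=1$, and we apply it in each variable.

If $\cF$ lies in $\cA_k$, then $W_z$ acts trivially on its fiber at the origin.
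The coinvariant algebra contains the trivial representation once. Therefore
$\cO_{\fh_z}\otimes_{\cO_{T_z}}\cF^{W_z}\to\cF$ is an isomorphism on that fiber,
and so is an isomorphism.

Conversely, let $\cF$ be pulled back from $T_z$. Its stalks at the other diagonal
points of $\bE^k$ are obtained by flat pullbacks and by taking isotypic parts for
the groups $\mu_2$, with the same operation applied to the first two variables.
They are still pulled back from the quotient by $(12)$. For isotypic parts, this
follows from
$$
\F[[u_1,u_2]]^{\pm1}=\F[[t_1,t_2]]\otimes_{\F[[t_1+t_2,\,t_1t_2]]}
\F[[t_1+t_2,u_1u_2]]\,,\qquad t_i=u_i^2\,.
$$

Finally, let $\cF\in\cA_k$ be right orthogonal to all $\Delta_z^\chi$. Local
cohomology along $z$, taken termwise, is right adjoint to the inclusion of
objects supported on $z$, and it preserves $\cA_k$. Apply it to
$\Hom_\C(\F,\cF)$. The result is a torsion complex on $T_z$ which is right
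orthogonal to all simple modules, so it is zero. Hence the term of $\cF$ on
$\sP^k$ is right orthogonal to all residue fields, and $\cF=0$.
\end{proof}

Let $\cV_z$ be the bundle on $X\times\fh_z$ induced by $M^{\boxtimes k}$. By
local duality, the value of $\Psi_k$ on a module $\Delta$ of finite length is
\begin{equation}
\Psi_k(\Delta)=\big(\cV_z^\vee\otimes\Delta\otimes\omega_{\fh_z}\big)^{G_z}[k]\,.
\label{nabla}
\end{equation}
This is a vector bundle on $X$, placed in degree $-k$. The group $W_z$ acts on a
generator of $\omega_{\fh_z}$ by the sign character.

We note that $\Psi_k(\Delta_z^\chi)\ne0$ for every $\chi$. Indeed, the coinvariant
algebra contains the sign character. Also, every character of $G_z/W_z$ occurs in
the fiber of $\cV_z$ at the origin, as one sees by taking powers of the two
eigenlines of $\mu_2$.

\section{Cyclic vectors}

\subsection{}

Let $m$ be a nonzero section of $V_0$. We may view $Bm$ as a map
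$(\pi_{1*}\cL)^\vee\to V_1$. Its determinant
$$
c(m)\in H^0(\bP_1,\cO(g))
$$
is the \emph{Casoratian} of $m$. Its zeros are the apparent singularities of the
scalar equation attached to $m$, compare \cite{LS}.

We have $c(m)\ne0$ if and only if $M$ is stable. Indeed, if $c(m)=0$, then $m$
generates a destabilizing subequation. Conversely, a destabilizing subequation
contains $m$, because $V_0/N_0$ has negative degree.

The complex $K=\RG(\bP_0,V_0)$ has rank $1$. Represent it on $X$ by a map of
vector bundles $K^0\to K^1$. Let $Z$ be the derived zero locus of the induced
section of $K^1(1)$ on the bundle of lines in $K^0$. It parametrizes stable
equations with a line of sections. The Koszul complex shows that the projection
$p:Z\to X$ satisfies
\begin{equation}
p_*\cO_Z(j)=\Sym^jK^\vee\,,\qquad j\ge0\,.
\label{push}
\end{equation}
The Casoratian is quadratic in $m$, so it maps $Z$ to the weighted projective
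stack $\bP(2,\dots,2)$, which is a $\mu_2$-gerbe over $\bP^g$.

\begin{Proposition}\label{p_affine}
The map $Z\to\bP(2,\dots,2)$ is affine.
\end{Proposition}

\begin{proof}
We may ignore the derived structure. Let $\widetilde Z$ be the stack of pairs
$(M,m)$ with $c(m)\ne0$. Put
$$
n=B^\dagger s_1^*(Bm)\,,\qquad c'=n\wedge s_0^*n\,.
$$
Then $c'$ is a section of a fixed line bundle on $E$, and $m\wedge n$ is
$\pi_1^*c$ times a fixed nonzero section. It is enough to show that $(c,c')$ is a
finite map from $\widetilde Z$ to the space of pairs with $c\ne0$.

The sections $m,n$ form a rational frame of $\pi_0^*V_0$. In this frame, $s_0$ acts by
\begin{equation}
s_0^*m=m\,,\qquad
(m\wedge n)\,s_0^*n=s_0^*(m\wedge n)\,n-c'\,m\,,
\label{pluck}
\end{equation}
while $s_1$ exchanges $Bm$ and $\delta^{-1}Bn$. So $c$ and $c'$ determine $(M,m)$ up to a
unique rational isomorphism, which is regular by Lemma \ref{l_rigid}. Our map is
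therefore representable and quasi-finite.

To see that it is proper, take a point of $\widetilde Z$ over the fraction field of a
discrete valuation ring $A$, such that $c,c'$ are integral and $c$ has nonzero reduction.
At the generic point of the special fiber of $E_A$, the section $m\wedge n$ is a unit.
So the only possible lattices there are the span of $m,n$ and its image under $B$. By
\eqref{pluck} and the sentence after it, they are invariant under $s_0$ and $s_1$,
respectively. Hence they descend to $\bP_0$ and $\bP_1$.

Together with the generic fibers, these lattices define reflexive sheaves on the
regular surfaces $\bP_{i,A}$. Such sheaves are locally free. The map $B$, the
section $m$ and the isomorphisms $\det V_i\cong\cO(-1)$ extend in codimension one,
hence everywhere. This gives the unique extension of our point.
\end{proof}

Since $p_*\cO_Z=\cO_X$, we conclude that
\begin{equation}
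H^i(X,\cF)=0\,,\qquad i>g\,,
\label{cd}
\end{equation}
for every quasicoherent sheaf $\cF$.

\subsection{}

\begin{Proposition}\label{p_cons}
If $\cG\in\bD(X)^{(g)}$ and $\Phi_g(\cG)=0$, then $\cG=0$.
\end{Proposition}

\begin{proof}
We have $K^\vee\cong\RG(\bP_0,V_0(-1))[1]$. So the hypothesis implies, over any
$\F$, that $\cG$ has no cohomology after it is tensored with any $g$ factors of
the form $K^\vee$ or $\xi_x^\vee$.

For $x\in\bP_1$, the section $Bm$ gives a map $\xi_x^\vee\to\cO_Z(1)^{\oplus2}$ on
$Z$. Its cone $Q_x$ has support $\{c(x)=0\}$. By \eqref{push}, the complex
$$
\cG'=p^*\cG\otimes\cO_Z(g-i)\otimes Q_{x_1}\otimes\dots\otimes Q_{x_i}
$$
satisfies $\RG(Z,\cG')=0$ for all $i\le g$.

Suppose $\cG\ne0$. As $p$ is surjective, $p^*\cG$ has nonempty support. Choose a
geometric point of the support whose Casoratian has the largest possible number of
distinct zeros. Extend scalars to its field, and let $x_1,\dots,x_i$ be these zeros.
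Then $\cG'\ne0$, and its support lies over the finitely many divisors that are made
of $x_1,\dots,x_i$. The automorphism $-1$ acts trivially on $\cG'$. By Proposition
\ref{p_affine}, the direct image of $\cG'$ on $\bP^g$ is a nonzero complex with
finite support. Hence $\RG(Z,\cG')\ne0$, a contradiction.
\end{proof}

\subsection{}\label{s_opers}

Now we put all apparent singularities on top of actual ones. Let
$\Sigma'=p_1+\dots+p_g$, and let $q$ be the canonical section of $\cO(\Sigma')$. Let
$V'\subset V_0$ be the subsheaf of sections $m$ such that $Bm$ vanishes on $\Sigma'$.
For $a\le g$, the map $B$ identifies $V'$ near $\pi_0(p_a)$ with a twist of $V_1$
near $\pi_1(p_a)$. So every fiber of $V'$ is isomorphic to some $\xi_x$, with $x$ in
the same orbit.

For $m\in H^0(V')$, write $Bm=q\mu$. The determinant of
\begin{equation}
\mu:\big(\pi_{1*}\cL(-\Sigma')\big)^\vee\to V_1
\label{mu}
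\end{equation}
is a constant, which is nonzero if $m\ne0$ and $M$ is stable. Let $\Op$ be the
space of pairs $(M,m)$ for which it equals $1$. These are the \emph{opers}. They
are stable, since $c(m)\ne0$.

\begin{Lemma}\label{l_op}
The space $\Op$ is a torsor under $H^0(\bP_0,\cO(g-1))$.
\end{Lemma}

\begin{proof}
The following argument works in families. The map \eqref{mu} is an isomorphism, so
$V_1$ and $\mu$ are fixed, and $\mu$ vanishes nowhere on $E$. The divisor $\Sigma'$
contains no fiber of $\pi_0$, so $m$ vanishes nowhere either. Thus
$V_0=\cO m\oplus\cO(-1)$, and the splittings form a torsor under $H^0(\bP_0,\cO(1))$.

Given a splitting, $B=(q\mu,\nu)$, where $\mu\wedge\nu=\delta/q$. The solutions of this
equation are
$$
\nu=\nu_0+f\mu\,,\qquad f\in H^0\big(E,\pi_0^*\cO(1)(\Sigma')\big)\,.
$$
A solution $\nu_0$ exists because the corresponding $H^1$ vanishes. A change of
splitting adds an element of $q\,H^0(\bP_0,\cO(1))$ to $f$. It remains to note that
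$\pi_{0*}\cO(\Sigma')/\cO\cong\cO(g-2)$.
\end{proof}

The complex $K'=\RG(\bP_0,V')$ has rank $1-g$. The zero locus built from $K'$, in
the way $Z$ was built from $K$, is $[\Op/\mu_2]$. It has the expected dimension
$g$, so its Koszul complex is a resolution. After a twist by $\cO(g)$, the terms of
this complex have no higher direct images on $X$. Therefore
\begin{equation}
\RG\big(X,\cF\otimes\Sym^g(K')^\vee\big)=\Gamma(\Op,\cF)
\label{oper}
\end{equation}
for any vector bundle $\cF\in\bD(X)^{(g)}$.

\subsection{}

Let $x_1,\dots,x_g\in\bP_0(\F)$ lie in distinct ordinary orbits, and put
$\xi_{\mathbf x}=\bigotimes\xi_{x_i}$. List the vertices in $\bP_0$ along the $i$th
orbit as $x_{i,j}$, $j\in\Z$, with $x_{i,0}=x_i$. Transporting the value of $m$ from
$x_{i,j}$ to $x_i$ gives a section $m_{i,j}$ of $\xi_{x_i}$ on $\Op$. It is well defined up
to a constant.

\begin{Proposition}\label{p_span}
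The products $m_{1,j_1}\otimes\dots\otimes m_{g,j_g}$ span $\Gamma(\Op,\xi_{\mathbf x})$
over $\F$.
\end{Proposition}

\begin{proof}
Since \eqref{mu} is an isomorphism, $m_{i,j}$ and $m_{i,j+1}$ form a frame of $\xi_{x_i}$.
Let $w_\pm$ be the two edges at $x_{i,j}$, and let $e$ span the summand $\cO(-1)$ there.
From the formula for $B$, the section $m_{i,j\pm1}$ is a nonzero constant multiple of
$$
e-\big((f/q)(w_\pm)+\textup{const}\big)\,m_{i,j}\,.
$$
Subtracting, we get a three-term relation
\begin{equation}
h_{i,j}\,m_{i,j}\in\F\,m_{i,j+1}+\F\,m_{i,j-1}\,,
\label{baxter}
\end{equation}
where $h_{i,j}$ is an affine function on $\Op$. Its linear part is the evaluation of
$H^0(\cO(g-1))$ at $x_{i,j}$. For any $j_1,\dots,j_g$, Lagrange interpolation shows that
$1,h_{1,j_1},\dots,h_{g,j_g}$ span all affine functions. So the span of the products is a
module over $\F[\Op]$. It contains a frame of $\xi_{\mathbf x}$.
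\end{proof}

Remark. The relation \eqref{baxter} is Baxter's equation. Solving it by interpolation is
how the quantum Hamiltonians are obtained in \cite{Sklyanin,ER,BT}.

\section{A vanishing theorem}

\subsection{}

\begin{Theorem}\label{t3}
Let $x_1,\dots,x_l\in\sP(\F)$, where $l\le2g+1$. If some orbit contains an odd number
of these points, counted with multiplicity, then
$$
\RG\big(X,\xi_{x_1}\otimes\dots\otimes\xi_{x_l}\big)=0\,.
$$
\end{Theorem}

We will use the standard filtration of local cohomology, see \cite{Teleman2,HL}. Let
$i:\fS\to Y$ be a quasi-smooth closed immersion, with normal bundle $\cN$ of rank $d$.
Then the local cohomology of a complex $\cF$ along $\fS$ has an exhaustive increasing
filtration with quotients
\begin{equation}
i_*\big(i^*\cF\otimes\Sym^j\cN\otimes\det\cN\big)[-d]\,,\qquad j\ge0\,.
\label{loc}
\end{equation}

\subsection{}

We start with bundles on one line. The next lemma is a special case of the
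Borel--Weil--Bott theory of \cite{Teleman1}, and we include the short proof. Let $\Bun^d$
be the stack of rank two bundles on $\bP^1$ with determinant $\cO(d)$.

\begin{Lemma}\label{l_parity}
If some point occurs an odd number of times among $x_1,\dots,x_l\in\bP^1(\F)$, then
$\RG(\Bun^d,\bigotimes V_{x_i})=0$.
\end{Lemma}

\begin{proof}
It is enough to treat $\Sym^jV_x\otimes\cF$, where $j$ is odd and $\cF$ is a product of
fibers at other points. The stack of Hecke modifications $U\subset V$ at $x$ is a
$\bP^1$-bundle over both $\Bun^d$ and $\Bun^{d-1}$, and $\cF$ is pulled back from either
side. The line bundle $V/U$ has degree $1$ on the fibers of the first projection and degree
$-1$ on the fibers of the second. Pushing its $j$th power forward in two ways, we get
$$
\RG(\Bun^d,\Sym^jV_x\otimes\cF)\cong
\RG(\Bun^{d-1},\Sym^{j-2}U_x\otimes\cF)[-1]\,.
$$
The right side is zero for $j=1$, and the lemma follows by induction.
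\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{t3}]
Write $\xi=\bigotimes\xi_{x_i}$. We first pass from $X$ to $\fX$. On $\fS_r$, the weights
of $\xi$ are at most $l$, and the functions have nonpositive weights. By Lemma
\ref{l_strata}, all weights in \eqref{loc} are at most $l-2(g+1)<0$. So there are no
invariants, and $\RG(X,\xi)=\RG(\fX,\xi)$.

Now use the Koszul resolution from Lemma \ref{l_smooth}. The direct image of $\cO_\fX$ on
$\fB_n$ is a finite iterated extension of shifts of $\bigoplus_j\Sym^jR^\vee$. So it is
enough to show, for a fixed large $n$ and all $j$, that
\begin{equation}
\RG\big(\fB_n,\xi\otimes\Sym^jR^\vee\big)=0\,.
\label{goal}
\end{equation}

The key point is that the left side is independent of $n\ge g+3$, whatever $j$ is.
Consider the stratum \eqref{split} with $\alpha+\beta>g+3$. It is the classifying stack of
an extension of a torus by a vector group. Let $\Gm$ act with weight $1$ on $\cO(a)$
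and $\cO(b)$, and with weight $-1$ on the other two summands. The vector group has weight
$2$, so its cohomology contributes nonpositive weights. The normal bundle has rank
$\alpha+\beta-2$ and weight $-2$.

The only positive weight in $R^\vee$ is $2$, and it comes from the entry \eqref{corner}.
That line bundle has negative degree. It therefore contributes to $\Sym R^\vee$ an
\emph{exterior} algebra on $\alpha+\beta-g-3$ generators. All weights in the cohomology
of \eqref{loc} are thus at most
$$
l+2(\alpha+\beta-g-3)-2(\alpha+\beta-2)=l-2(g+1)<0\,.
$$
So the stratum has no local cohomology, as claimed.

We may now fix $j$ and take $n$ as large as we like. The complex $\Sym^jR^\vee$ is a summand of
$$
(R^\vee)^{\otimes j}=\RG\Big(E^j,
\big(\pi_0^*V_0\otimes\pi_1^*V_1^\vee\otimes\cL^{-1}[1]\big)^{\boxtimes j}\Big)\,.
$$
Take the cohomology along $\fB_n$ first. We get a complex on $E^j$. Its fiber at a geometric
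point $(w_1,\dots,w_j)$ is the cohomology on $\fB_n$ of a product of $l+2j$ fibers of $V$.
They are taken at the points $x_i$ and at both ends of every edge $w_i$.

By the same count of weights, this cohomology equals the cohomology on all of $\fB$ as soon
as $n>l+2j$. Both ends of an edge lie in the same orbit, so some orbit still contains an odd
number of the points. Hence some vertex occurs an odd number of times. By Lemma
\ref{l_parity} and the K\"unneth formula, the fiber is zero. This proves \eqref{goal}.
\end{proof}

\section{Orthogonality}

\subsection{}

Let $S$ be a regular scheme of finite dimension over $\F$. We call a complex $C$ on $S$
\emph{short} if $C\otimes\cF$ lies in degrees $[0,g]$ for every quasicoherent sheaf $\cF$.
By \eqref{cd}, the direct image of any vector bundle on $X\times S$ is short.

\begin{Lemma}\label{l_short}
Let $C$ be short, and suppose all points of its support have codimension at least $g$. Then
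$C$ is concentrated in degree $g$, and every point of its support is a specialization of a
point of the support that has codimension exactly $g$.
\end{Lemma}

\begin{proof}
Let $Y$ be the closure of the support under specialization. Then
$C\cong C\otimes\RG_Y(\cO_S)$, and the local cohomology $\RG_Y(\cO_S)$ vanishes in degrees
below the codimension of $Y$. This proves the first claim, and shows that $C=0$ if the
codimension exceeds $g$. The second claim follows by localizing.
\end{proof}

\subsection{}

\begin{Proposition}\label{p_one}
Let $x_1,\dots,x_g\in\bP_0(\F)$ lie in distinct ordinary orbits. Then the complex
$\RG(X,\xi_{\mathbf x}\otimes(V_0^\vee)^{\boxtimes g})$ on $\bP_0^g$ has stalk $\F[-g]$ at
the point $\mathbf x$.
\end{Proposition}

\begin{proof}
We may replace $V_0$ by the sheaf $V'$ of Section \ref{s_opers}. Consider
$$
C=\RG\Big(X,\xi_{\mathbf x}\otimes
\big((V')^\vee\otimes\omega_{\bP_0}[1]\big)^{\boxtimes g}\Big)\,.
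$$
By Theorem \ref{t3}, it is supported at the points $\mathbf y$ which have one coordinate in
the orbit of each $x_i$. By Lemma \ref{l_short}, it is a direct sum of torsion modules
$C_{\mathbf y}$ in degree $0$. The group $S(g)$ permutes these points freely. Take the
invariant global sections, and use Serre duality and \eqref{oper}. We get
$$
\bigoplus_{\mathbf y}C_{\mathbf y}=\Gamma(\Op,\xi_{\mathbf x})\,,\qquad
\mathbf y=(x_{1,j_1},\dots,x_{g,j_g})\,.
$$

Evaluation at $y_i$ is a map $K'\to\xi_{y_i}\cong\xi_{x_i}$. Under Serre duality it is the class
of a simple pole at $y_i$, so it comes from local cohomology at $y_i$. The product of these $g$
classes therefore lies in $C_{\mathbf y}$. Its image in $\Gamma(\Op,\xi_{\mathbf x})$ is
$m_{1,j_1}\otimes\dots\otimes m_{g,j_g}$. By Proposition \ref{p_span}, each $C_{\mathbf y}$ is
spanned by this one element. Finally, $C_{\mathbf x}\ne0$, because $\xi_{\mathbf x}$ has a nonzero
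endomorphism.
\end{proof}

\subsection{}

We now allow the points to collide and to fall on special orbits. Let $z$ and $y$ be
collections of $g$ orbits each. Consider the short complex
$$
\cK=\RG\big(X,\cV_z^\vee\boxtimes\cV_y\big)
$$
on $\fh_z\times\fh_y=\Spec\F[[u_1,\dots,u_{2g}]]$. Products of formal discs are
understood to be completed.

By a \emph{pairing} we mean a subspace of codimension $g$ obtained as follows. Divide the $2g$
variables into pairs, so that both members of a pair belong to the same orbit. For each pair
impose $u_i=u_j$. If the orbit is singular, $u_i=-u_j$ is also allowed.

\begin{Lemma}\label{l_pair}
The complex $\cK$ is supported on the union of the pairings. At the generic point of a pairing,
it is a module of length one in degree $g$. If a reflection in $W_z$ fixes the pairing
pointwise, then it acts trivially on this module.
\end{Lemma}

\begin{proof}
The direct image of $\cV$ under $u\mapsto u^2$ is the sum of the lattices $V_0$ and $V_1$. So
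after this finite map, $\cK$ becomes a sum of complexes to whose fibers Theorem \ref{t3} applies.
An element of $\Gamma$ that relates points of two formal discs also relates their centers.
Therefore two of our variables lie in one orbit only if they belong to the same disc and are
equal, or opposite in the singular case. This proves the first claim.

At the generic point of a pairing, the $g$ pairs lie in distinct ordinary orbits. Pick one
variable from each pair, and identify the fibers along orbits using $B$. Since $V$ is locally
self-dual, the second claim follows from Proposition \ref{p_one} by flat base change.

Let the reflection act on this module by $\epsilon=\pm1$. The degree $0$ part of the fiber of
$\cK$ is $\Tor_g$, which is the module times the determinant of the conormal space. So the
reflection acts on it by $-\epsilon$. On the other hand, this part is the space of sections of a
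product of $g$ bundles of the form $\xi_x\otimes\xi_x$, and the reflection exchanges the two
factors in one of them. The product of the $g$ determinants is a nonzero section, and it
changes sign. Hence $\epsilon=1$.
\end{proof}

\subsection{}

\begin{Proposition}\label{p_top}
For a collection $z$ of $g$ orbits, the unit $\Delta_z^\chi\to\Phi_g\Psi_g(\Delta_z^\chi)$ is an
isomorphism.
\end{Proposition}

\begin{proof}
Let $C$ be the part of $\cK$ on which $W_z$ acts by the sign character. It is a short complex on
$T_z\times\fh_y$. By \eqref{nabla},
\begin{equation}
\bigoplus_\chi\Phi_g\Psi_g(\Delta_z^\chi)\big|_{\fh_y}=C[g]\otimes_{\cO_{T_z}}\F\,.
\label{fiber}
\end{equation}
Suppose a pairing joins two variables of $\fh_z$. Then it is fixed by a reflection in $W_z$, and
$C$ vanishes at its generic point by Lemma \ref{l_pair}. By Lemma \ref{l_short}, $C$ is supported
on the images of the remaining pairings, which join every variable of $\fh_z$ to a variable of
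$\fh_y$.

If $y\ne z$, there are no such pairings and $C=0$. This remains true over all extensions of $\F$,
so $\Phi_g\Psi_g(\Delta_z^\chi)$ is supported on $z$. In particular, its support consists of
closed points. This forces the product \eqref{wedge} to vanish, so the object lies in $\cA_g$.

If $y=z$, the remaining pairings are the graphs of the elements of $G_z$. They lie in the set
where the $g$ basic invariants of $G_z$ take the same values on the two factors. The local
cohomology of the structure sheaf along this set is $H[-g]$, where $H$ is a union of finite free
modules over $\cO_{T_z}$. For any module $\cF$ over $\cO_{T_z}$ we get
$$
C\otimes_{\cO_{T_z}}\cF\cong C\otimes\big(H\otimes_{\cO_{T_z}}\cF\big)[-g]\,.
$$
As $C$ is short, the left side lies in degrees $\le g$ and the right side in degrees $\ge g$.
Therefore $C[g]$ is a flat module over $\cO_{T_z}$.

By Lemma \ref{l_pair}, $\cK$ has dimension $|G_z|$ over the function field of $\fh_z$. By Galois
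descent, $C$ has generic rank $|G_z|$ over $T_z$. Independent elements in the closed fiber of a
flat module lift to independent elements. Hence \eqref{fiber} is a module of length at most $|G_z|$.

The unit is nonzero, because it is adjoint to the identity of $\Psi_g(\Delta_z^\chi)\ne0$. By Lemma
\ref{l_local}, it is the flat pullback of a map on $T_z$ whose source is simple. So it is injective.
The lengths of the modules $\Delta_z^\chi$ add up to $|G_z|$, and therefore all the units are
isomorphisms.
\end{proof}

\subsection{}

\begin{Proposition}\label{p_all}
For a collection $z$ of $k\le g$ orbits, the unit $\Delta_z^\chi\to\Phi_k\Psi_k(\Delta_z^\chi)$ is an
isomorphism.
\end{Proposition}

\begin{proof}
Write $\nabla^\chi_z=\Psi_k(\Delta_z^\chi)$. Let $y$ be another collection of $k$ orbits. Choose
points $w_1,\dots,w_{g-k}$ in distinct ordinary orbits that do not occur in $y$ or $z$, and let $w$
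be the collection of these orbits. By \eqref{nabla},
$$
\nabla^\chi_{z+w}=\nabla_z^\chi\otimes\bigotimes_i\xi_{w_i}^\vee[1]\,.
$$
We have $\xi_{w_i}^\vee\otimes\xi_{w_i}=\cO\oplus\ad\xi_{w_i}$. So the fiber of
$\Phi_k(\nabla^\chi_z)$ at $y$ is, up to a shift, a summand of the fiber of
$\Phi_g(\nabla^\chi_{z+w})$ at $y+w$. It follows that $\Phi_k(\nabla_z^\chi)$ is supported on $z$.
As before, it lies in $\cA_k$. By Lemma \ref{l_local}, it remains to show that the maps
\begin{equation}
\Ext^\bullet(\Delta_z^{\chi'},\Delta_z^\chi)\to\Ext^\bullet_X(\nabla_z^{\chi'},\nabla_z^\chi)
\label{ks}
\end{equation}
are isomorphisms.

We know this for $z+w$. The source of the map for $z+w$ is the source of \eqref{ks} times an exterior
algebra, with one generator for each $w_i$. The $i$th generator goes to the class of the first order
deformation of $\xi^\vee_{w_i}$ obtained by moving $w_i$. This class lies in $H^1(X,\ad\xi_{w_i})$,
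because the determinant does not vary. So the map for $z+w$ is a direct sum, over the subsets
$J\subset\{1,\dots,g-k\}$, of maps
$$
\Ext^{\bullet-|J|}(\Delta_z^{\chi'},\Delta_z^\chi)\to
\Ext_X^\bullet\Big(\nabla_z^{\chi'},\nabla_z^\chi\otimes\bigotimes_{i\in J}\ad\xi_{w_i}\Big)\,.
$$
Each summand must be an isomorphism, and the one with $J=\varnothing$ is \eqref{ks}.
\end{proof}

For distinct ordinary orbits, this is the formula \eqref{planch}.

\subsection{}

\begin{proof}[Proof of Theorem \ref{t1}]
The functor $\Phi_k\Psi_k$ preserves colimits and commutes with restriction of scalars. By
Proposition \ref{p_all} and Lemma \ref{l_local}, the unit $\cF\to\Phi_k\Psi_k(\cF)$ is an isomorphism
for all $\cF\in\cA_k$. So $\Psi_k$ is fully faithful on $\cA_k$.

By \eqref{crit}, the image of $\cA_k$ lies in $\Ker\Phi_{k-2}$, and hence in $\Ker\Phi_{k-4}$ and so
on. By adjunction, this is the required semiorthogonality.

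If $\cG\in\Ker\Phi_{k-2}$, then $\Phi_k(\cG)\in\cA_k$, and the cone of
$$
\Psi_k\Phi_k(\cG)\to\cG
$$
lies in $\Ker\Phi_k$. Start with any $\cG\in\bD(X)^{(g)}$, and apply this successively for all
$k\equiv g \bmod 2$ in increasing order. We end in $\Ker\Phi_g$, which is zero by Proposition
\ref{p_cons}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The category $\bD(\fX)$ decomposes into $\bD(X)$ and the categories of complexes supported on the
disjoint closed sets $\fS_r$. In view of Theorem \ref{t1}, it remains to decompose each of the latter.

The objects $i_{r*}\cO(w)$ are perfect, and $-1$ acts on them by $(-1)^w$. If $\cG$ is right orthogonal
to all of them, then $i_r^!\cG=0$, because $\fS_r$ is a quotient of an affine derived scheme by $\Gm$.
By \eqref{loc}, $\cG$ then has no local cohomology along $\fS_r$. So these objects generate.

The complex $R\Hom(i_{r*}\cO(w),i_{r*}\cO(w'))$ has a finite filtration with quotients
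$$
\RG\big(\fS_r,\Lambda^j\cN\otimes\cO(w'-w)\big)[-j]\,.
$$
By Lemma \ref{l_strata}, the normal bundle and the coordinates on $\mathbb{A}^{g+1}$ have negative
weight. Hence the complex is zero for $w'<w$, and equals $\C[\varepsilon]$ for $w'=w$.
\end{proof}

\end{document}
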